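\documentclass[a4paper,10pt]{article}
\usepackage[english]{babel}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbf{R}}
\newcommand{\p}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\ud}{\,\mathrm{d}}
\renewcommand{\div}{\operatorname{div}}
\newcommand{\cH}{\mathcal{H}}

\title{Derivation of the Stokes-transport system and of Einstein's correction from randomly placed rigid particles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We derive the Stokes-transport system as the mean-field limit of $N$ rigid particles sedimenting in a Stokes fluid, in a bounded container or in $\R^3$, with no assumption on their minimal distance. The particles may have arbitrary shapes and may touch each other or the wall. Their volume fraction $\phi$ may be anywhere between $1/N$ and $1$, up to logarithmic factors. This gives propagation of chaos for random suspensions throughout that range, where the separation assumptions of earlier derivations fail. The error is of order $(\log N/N)^{1/3}+\phi$ in the infinite Wasserstein distance. For spheres, we prove that the term of order $\phi$ is accounted for by Einstein's effective viscosity.
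\end{abstract}

\section{Introduction}

The subject of this paper is the microscopic origin of the Stokes-transport system
\begin{equation}\label{eq:st}
\left\{
\begin{array}{rcll}
\p_t\rho+u\cdot\nabla\rho&=&0&\text{in }\R_+\times\Omega,\\
-\Delta u+\nabla p&=&-\rho e_z&\text{in }\R_+\times\Omega,\\
\div u&=&0&\text{in }\R_+\times\Omega,\\
u&=&0&\text{on }\R_+\times\p\Omega.
\end{array}
\right.
\end{equation}
Here $e_z$ points upward, and $\Omega$ is either $\R^3$ or a smooth, bounded, simply connected domain of $\R^3$. For bounded densities, global well-posedness is due to Höfer \cite{H} and Mecherbet \cite{M2} in $\R^3$ and to Leblond \cite{L} in bounded domains. The system is meant to describe a cloud of small heavy particles, with number density $\rho$, settling in a viscous fluid. Our goal is to prove that it does so when the particles are placed at random in a container.

The particles are the sets $P_i=X_i+RQ_iS_i$, $1\le i\le N$, with centers $X_i\in\Omega$ and orientations $Q_i\in SO(3)$. The shapes $S_i$ are connected open sets with $B(0,\kappa)\subset S_i\subset B(0,1)$, for a fixed $\kappa>0$. Inertia is neglected, and each particle carries the weight $1/N$ at its center. If $\Sigma$ is the fluid stress and $\nu$ the outer normal to the particles, the equations are
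\begin{equation}\label{eq:micro}
\left\{
\begin{array}{ll}
-\Delta u+\nabla p=0,\quad \div u=0&\text{in }\Omega\setminus\bigcup_i\overline{P_i},\qquad u=0\text{ on }\p\Omega,\\[2pt]
u=V_i+\omega_i\times(x-X_i)&\text{in }P_i,\\[2pt]
\int_{\p P_i}\Sigma\nu=\frac1Ne_z,&\int_{\p P_i}(x-X_i)\times\Sigma\nu=0,\\[2pt]
\dot X_i=V_i,&\dot Q_i=\omega_i\times Q_i.
\end{array}
\right.
\end{equation}
A \emph{motion} is a solution of \eqref{eq:micro} in the sense of Appendix \ref{ap:motion}. This notion includes classical solutions and continues them for all time, even if contacts occur. We write
\[
\mu_N=\frac1N\sum_i\delta_{X_i},\qquad \phi=\frac{4\pi}3NR^3 .
\]
For spheres, $\phi$ is the solid volume, which we call the volume fraction.

After the work of Jabin and Otto \cite{JO} on the non-interacting regime, Höfer \cite{H} proved that $\mu_N$ converges to a solution of \eqref{eq:st}. He assumed that $\phi\log N\to0$ and that the minimal distance between particles is of order $N^{-1/3}$. Mecherbet \cite{M1} allowed smaller distances when $R\simeq1/N$. Höfer and Schubert obtained Einstein's correction for well-separated particles \cite{HS1}, and later included a small inertia \cite{HS2}. These results concern spheres in $\R^3$. All of them require every distance between two particles to be large compared with $R$, and their proofs propagate this property.

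A random configuration contains about $N\phi$ pairs whose gap is smaller than $R$. Thus the separation assumption fails as soon as $N\phi\gg1$, and lubrication forces, which are singular in the gaps, are present from the start. Probabilistic methods for singular mean-field limits, such as \cite{BDJ}, deal with binary interactions and do not apply to \eqref{eq:micro}. Clusters of small bodies have been allowed in a Navier--Stokes fluid \cite{FRZ,BFRZ}, in regimes where they leave no trace on the limiting flow. To our knowledge, \eqref{eq:st} has not been derived from \eqref{eq:micro} in the presence of close contacts.

We work in the regime
\begin{equation}\label{eq:regime}
\frac{(\log N)^A}{N}\le\phi\le\frac1{(\log N)^A},
\end{equation}
which contains every power law $\phi=N^{-a}$ with $0<a<1$. The exponent is universal. We take $A=700$ and make no attempt to lower it. Set
\[
d=N^{-1/3},\qquad \ell=\Big(\frac{\log N}N\Big)^{1/3},\qquad \eps=\frac Rd+\frac{d^2}R .
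\]
Then \eqref{eq:regime} implies $\eps\le(\log N)^{-200}$ for large $N$. Initially, the particles are disjoint and contained in $\Omega$, and their centers $X_i^0$ satisfy:
\begin{itemize}
\item[(H1)] every ball of radius $\ell$ contains at most $M\log N$ centers;
\item[(H2)] at most $\eps^{1/4}N$ centers have another center within distance $\eps^{1/8}d$.
\end{itemize}
By (H1), the coarse-grained initial density
\begin{equation}\label{eq:coarse}
\rho_0^N=\frac1N\sum_i\frac{\mathbf 1_{A_i}}{|A_i|},\qquad A_i=B(X_i^0,\ell)\cap\Omega,
\end{equation}
is bounded uniformly in $N$. Our first result compares the particles with the solution issued from it.

\begin{theorem}\label{thm:1}
There exist $C,c,N_0>0$, depending only on $\Omega,\kappa,M$, with the following property. Assume $N\ge N_0$, \eqref{eq:regime}, (H1) and (H2). Let $\rho^N$ be the solution of \eqref{eq:st} with datum $\rho_0^N$, and let $Y$ be its flow. Then every motion satisfies, for $0\le t\le c\log(1/\eps)$,
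\[
\max_i|X_i(t)-Y(t,X_i^0)|+W_\infty\big(\mu_N(t),\rho^N(t)\big)\le Ce^{Ct}(\ell+\phi).
\]
\end{theorem}

The term $\ell$ is the coarse-graining length. For spheres, the term $\phi$ can be removed by giving the suspension Einstein's viscosity $1+\frac52\phi\rho$, that is, by replacing the second equation of \eqref{eq:st} with
\begin{equation}\label{eq:einstein}
-\div\big((2+5\phi\rho)Du\big)+\nabla p=-\rho e_z .
\end{equation}
Weak solutions of such systems are constructed in \cite{NPD}. We do not need them to be unique.

\begin{theorem}\label{thm:2}
In the setting of Theorem \ref{thm:1}, assume that $S_i=B(0,1)$ for all $i$. Let $\rho^{N,\phi}$ be any weak solution of \eqref{eq:st} modified by \eqref{eq:einstein}, with datum $\rho_0^N$. Then, for $0\le t\le c\log(1/\eps)$,
\[
W_\infty\big(\mu_N(t),\rho^{N,\phi}(t)\big)\le Ce^{Ct}(\ell+\delta_N\phi),
\]
where $\delta_N\to0$ as $N\to\infty$ and $\delta_N$ depends only on $N,\Omega,M$.
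\end{theorem}

On bounded time intervals the error is thus $o(\phi)$ whenever $\phi\gg\ell$. Both theorems apply to the usual hard-core model of a random suspension.

\begin{theorem}\label{thm:3}
Let $\rho_0$ be a bounded probability density on $\Omega$ with bounded support, and assume \eqref{eq:regime}. Let the initial centers have the law $\rho_0^{\otimes N}$ conditioned on the balls $B(X_i^0,R)$ being disjoint and contained in $\Omega$. The orientations are arbitrary. Then, for some $M=M(\rho_0)$, (H1) and (H2) hold with probability tending to $1$.

Moreover, let $\rho$ solve \eqref{eq:st} with datum $\rho_0$, and let $T,\delta>0$. With probability tending to $1$, every motion satisfies
\[
\sup_{t\le T}W_1\big(\mu_N(t),\rho(t)\big)\le\delta .
\]
\end{theorem}

As in \cite{M1,HS1}, we follow Hauray's scheme \cite{Ha}, which runs a Gronwall argument on the distance $W_\infty$. That scheme is usually closed by controlling the minimal distance. We control only the number of particles in balls of radius $d$. Nearby particles are gathered into groups, and we never describe what happens inside a group. We split the velocity exactly into the fields generated by the groups. The energy of each field is bounded by a variational argument that does not see the gaps, and its far field is bounded by duality. It follows that the relative velocity of two particles is Lipschitz in their distance, up to an error much smaller than $d$. This is enough to propagate the bound on the number of particles.

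The splitting is in the spirit of the method of reflections used in \cite{JO,H}. A counting quantity appears in \cite{M1}, alongside the minimal distance. Treating close particles together is familiar from the static theory of effective viscosity \cite{GH,DG}, and cutting off a vector potential is a standard device in fluid-solid interaction.

Two regimes are left open. We do not reach a fixed volume fraction. We also do not treat random data with $\phi\lesssim1/N$, where the settling speed $1/(NR)$ of a single particle is no longer small compared with $d$.

Section \ref{sec:static} studies the velocities of a fixed configuration. Section \ref{sec:dynamic} contains the proofs of the three theorems. The construction of motions and two technical lemmas are deferred to the appendix.

\subsection*{Definitions and notations}

We write $Du$ for the symmetric gradient and $W_p$ for the Wasserstein distances. Let $\cH$ be the space of divergence-free fields in $H_0^1(\Omega)$, or in $\dot H^1(\R^3)$ if $\Omega=\R^3$. Its elements are extended by zero to $\R^3$, and its scalar product is
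\[
\langle u,v\rangle=\int\nabla u:\nabla v=2\int Du:Dv,\qquad \|u\|=\langle u,u\rangle^{1/2}.
\]
A field $v$ is \emph{rigid} on $P_i$ if $Dv=0$ there. For a set of indices $I$ we put
\[
F_I(v)=-\frac1N\sum_{i\in I}\frac1{|B(X_i,\kappa R)|}\int_{B(X_i,\kappa R)}v\cdot e_z .
\]
For a field rigid on $P_i$, the average in this formula is $v(X_i)\cdot e_z$. The first three lines of \eqref{eq:micro} are understood weakly: $u$ is the unique element of $\cH$ that is rigid on all particles and satisfies
\begin{equation}\label{eq:weak}
\langle u,v\rangle=F_{\{1,\dots,N\}}(v)\quad\text{for all }v\in\cH\text{ rigid on all particles}.
\end{equation}
This defines $u$, $V_i$ and $\omega_i$ for every configuration $q=(X_i,Q_i)_i$, even one with overlaps.

Constants $C$ depend only on $\Omega,\kappa,M$. The integer $N$ is always assumed large in terms of these, and $o(1)$ terms are uniform in everything else.

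\section{The Stokes problem with rigid particles}\label{sec:static}

In this section we fix a configuration with centers in $\Omega$. Overlaps with other particles or with the wall are allowed. We set
\[
n=\eps^{-1/100},\qquad w=\eps^{1/4}d,\qquad \sigma=\eps^{1/2}d,
\]
and we will often use that
\begin{equation}\label{eq:sizes}
R+\frac1{NR}=\eps d,\qquad d\le\eps^2,\qquad \phi+R\le C\eps^3,\qquad \log N\le n^{1/2}.
\end{equation}
We assume that:
\begin{itemize}
\item[(A1)] every ball of radius $d$ contains at most $n$ centers;
\item[(A2)] at most $\eps^{1/4}N$ centers have another center within distance $w$;
\item[(A3)] $W_\infty(\mu_N,\rho)\le\eta$, where $d\le\eta\le\eps$ and $\rho\le M$ is a probability density on $\Omega$.
\end{itemize}

\subsection{Preliminaries on the Green function and statement of the estimates}

Let $G(x,y)=G(y,x)^T$ be the Green matrix of the Stokes problem in $\Omega$. It vanishes when $x$ or $y$ lies on $\p\Omega$, and we extend it by zero. We use the classical bounds
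\begin{equation}\label{eq:green}
|\nabla_x^a\nabla_y^bG(x,y)|\le C|x-y|^{-1-a-b},\qquad x,y\in\Omega,\quad a+b\le2 .
\end{equation}
They are explicit in $\R^3$; see \cite{O,S} for smooth bounded domains. For a symmetric matrix $E$, put $(\Gamma(x,y)E)_\alpha=\sum_{\beta,\gamma}\p_{y_\gamma}G_{\alpha\beta}(x,y)E_{\beta\gamma}$, and define
\[
u_\rho(x)=-\int G(x,y)e_z\,\rho(y)\ud y,\qquad
u^1_\rho(x)=-5\int\Gamma(x,y)Du_\rho(y)\,\rho(y)\ud y .
\]
Thus $u_\rho$ is the velocity in \eqref{eq:st}, and $\langle u_\rho^1,v\rangle=-5\int\rho\,Du_\rho:Dv$ for $v\in\cH$. By \eqref{eq:green},
\begin{equation}\label{eq:reg}
\|u_\rho\|_{C^{1,1/2}(\overline\Omega)}+\|u_\rho^1\|_{C^{1/2}(\overline\Omega)}\le C .
\end{equation}
The aim of this section is the following result.

\begin{proposition}\label{prop:static}
There is $L=L(\Omega,\kappa,M)\ge1$ such that, under (A1)--(A3), for all $i,j$,
\begin{align}
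|V_i-V_j|&\le L|X_i-X_j|+\sigma,\label{eq:lip}\\
|V_i-u_\rho(X_i)|&\le L(\eta+\phi).\label{eq:cons}
\end{align}
If the particles are the balls $B(X_i,R)$, then also
\begin{equation}\label{eq:cons2}
|V_i-u_\rho(X_i)-\phi\,u_\rho^1(X_i)|\le L\eta+o(\phi).
\end{equation}
\end{proposition}

\subsection{Groups and clusters}

Join two indices when their centers are at distance less than $w$, and call the connected components \emph{groups}. Define \emph{clusters} in the same way with $4R$ in place of $w$. Since $4R\le w$, each group is a union of clusters.

A group has at most $n$ elements. Otherwise it would contain $\lfloor n\rfloor+1$ centers within distance $nw<d$ of one of them, against (A1). A particle is \emph{isolated} if it is alone in its group and its center is at distance at least $w$ from $\p\Omega$.

The following two lemmas are proved in Appendices \ref{ap:sums} and \ref{ap:cut}.

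\begin{lemma}\label{lem:sums}
Let $I$ be a group, and let $x\in\Omega$ be within distance $w/4$ of one of its centers.

1. We have
\[
\frac1N\sum_{j\notin I}\frac1{|x-X_j|^2}\le C,\qquad
\frac1N\sum_{j\notin I}\frac1{|x-X_j|^3}\le\frac1\eps,\qquad
\frac1N\sum_{\substack{j\notin I\\ j\text{ not isolated}}}\frac1{|x-X_j|^2}\le Cn\eps^{1/12}.
\]

2. Let $k\in\{1,2\}$, and let $f$ satisfy $|f(y)|\le|x-y|^{-k}$ and $|\nabla f(y)|\le|x-y|^{-k-1}$ in $\Omega$. Then
\[
\Big|\frac1N\sum_{j\notin I}f(X_j)-\int f\rho\Big|\le
\begin{cases}C\eta&\text{if }k=1,\\ C\eps^{1/2}&\text{if }k=2.\end{cases}
\]
For $k=2$, this remains true if $f$ is multiplied by a function of norm at most $1$ in $C^{1/2}(\overline\Omega)$.
\end{lemma}

For a cluster $K$, let $U_K=\bigcup_{i\in K}B(X_i,2R)$. These open sets are connected and pairwise disjoint.

\begin{lemma}\label{lem:cut}
For each cluster $K$ there are a ball $B_K=B(x_K,8|K|R)\supset U_K$ and a linear operator $\Pi_K$ with the following properties. The operator maps divergence-free fields of $H^1(B_K)$ to divergence-free fields of $H^1(\R^3)$ supported in $U_K$.

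1. $\Pi_K$ is bounded on $\cH$, and $\Pi_Kv=v$ on the particles of $K$.

2. Either $U_K\subset\Omega$ and $x_K$ is one of the centers of $K$, or $x_K\notin\overline\Omega$.

3. If $v\in\cH$ is Lipschitz on $B_K$, then $\Pi_K(v-v(x_K))\in\cH$ and
\[
\|\nabla\Pi_K(v-v(x_K))\|_{L^\infty}\le C|K|^2\|\nabla v\|_{L^\infty(B_K)} .
\]

4. If $K$ is an isolated particle and $\bar v$ is the mean of $v$ on $B_K$, then $\|\Pi_K(v-\bar v)\|\le C\|\nabla v\|_{L^2(B_K)}$.
\end{lemma}

The radius of $B_K$ is at most $8nR=o(w)$. Hence Lemma \ref{lem:sums} applies at every point $x\in B_K\cap\Omega$, with $I$ the group containing $K$. For such a point and a cluster $K'\not\subset I$, we have $|x-x_{K'}|\ge w/2$, and $|x-x_{K'}|$ is comparable to $|x-X_j|$ for all $j\in K'$.

\subsection{The field generated by a cluster}

Define $u_K\in\cH$ by
\[
\langle u_K,v\rangle=\langle u,\Pi_Kv\rangle\qquad\text{for all }v\in\cH .
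\]
For any $v\in\cH$, the field $v-\sum_K\Pi_Kv$ vanishes on all particles, so it is orthogonal to $u$ by \eqref{eq:weak}. Therefore
\[
u=\sum_Ku_K .
\]
If $v$ is rigid on the particles of $K$, then $\Pi_Kv$ is rigid on all particles, and \eqref{eq:weak} gives
\begin{equation}\label{eq:weakK}
\langle u_K,v\rangle=F_K(v).
\end{equation}
For a group $I$, we write $u_I=\sum_{K\subset I}u_K$ and $u_{I^c}=u-u_I$. Let us compare $u_K$ with the field of point forces, by setting
\[
r_K=u_K+\frac1N\sum_{j\in K}G(\cdot,X_j)e_z .
\]

\begin{lemma}\label{lem:far}
For $a\in\{0,1\}$ and $x\in\Omega$ with $|x-x_K|\ge w/4$,
\[
|\nabla^ar_K(x)|\le C|K|^2\Big(\|\nabla u\|_{L^1(U_K)}+\frac RN\Big)|x-x_K|^{-2-a}.
\]
\end{lemma}

\begin{proof}
Let $g\in C_c^\infty(\Omega;\R^3)$ be supported in $\{|x-x_K|>w/4\}$, and let $v=\int G(\cdot,x)g(x)\ud x$. Then $v\in\cH$ is Lipschitz on $B_K$, and $\int u_K\cdot g=\langle u,\Pi_Kv\rangle$.

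The field $\Pi_K(v(x_K))$ belongs to $\cH$ and is rigid on all particles. Indeed, by Lemma \ref{lem:cut}, either it is supported in $\Omega$, or $v(x_K)=0$. Thus \eqref{eq:weak} yields
\[
\int r_K\cdot g=\big\langle u,\Pi_K(v-v(x_K))\big\rangle+\frac1N\sum_{j\in K}\big(v(X_j)-v(x_K)\big)\cdot e_z .
\]
By Lemma \ref{lem:cut}, the right-hand side is at most
\[
C|K|^2\big(\|\nabla u\|_{L^1(U_K)}+R/N\big)\|\nabla v\|_{L^\infty(B_K)} .
\]
Now \eqref{eq:green} gives $\|\nabla v\|_{L^\infty(B_K)}\le C\int|g(x)|\,|x-x_K|^{-2}\ud x$, and the case $a=0$ follows by duality. For $a=1$, take $g=\p_\alpha\tilde g$ and use $\|\nabla v\|_{L^\infty(B_K)}\le C\int|\tilde g(x)|\,|x-x_K|^{-3}\ud x$.
\end{proof}

The next bound is the only information we use about the flow inside a group. It does not depend on the gaps.

\begin{lemma}\label{lem:energy}
Let $I$ be a group and $y,\zeta\in\cH$. Assume that $\langle y,v\rangle=F_I(v)$ for all $v\in\cH$ rigid on the particles of $I$, and that $y+\zeta$ is rigid on these particles. Then
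\[
\|y\|\le C\big(\|\zeta\|+|I|N^{-1}R^{-1/2}\big).
\]
\end{lemma}

\begin{proof}
The embedding $\cH\subset L^6$ gives $|F_I(v)|\le C|I|N^{-1}R^{-1/2}\|v\|$. Take $v=y+\zeta$ and apply Young's inequality to $\|y\|^2=F_I(y+\zeta)-\langle y,\zeta\rangle$.
\end{proof}

\subsection{Proof of estimates \eqref{eq:lip} and \eqref{eq:cons}}

\paragraph{The strain felt by a group:} Set
\[
\Lambda=\max_I\max_{K\subset I}\|\nabla u_{I^c}\|_{L^\infty(B_K)},
\]
which is finite by Lemma \ref{lem:far}. Given a group $I$, let
\[
\zeta=\sum_{K\subset I}\Pi_K\big(u_{I^c}-u_{I^c}(x_K)\big).
\]
On the particles of $K\subset I$ we have $u_I+\zeta=u-u_{I^c}(x_K)$, which is rigid. Lemma \ref{lem:cut} gives $\|\zeta\|\le C|I|^{5/2}\Lambda R^{3/2}$. By \eqref{eq:weakK}, Lemma \ref{lem:energy} applies to $y=u_I$, so that
\begin{equation}\label{eq:uI}
\|u_I\|\le C|I|^{5/2}\big(\Lambda R^{3/2}+N^{-1}R^{-1/2}\big).
\end{equation}
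Consequently, for $K\subset I$,
\[
\|\nabla u\|_{L^1(U_K)}\le|U_K|\Lambda+|U_K|^{1/2}\|u_I\|\le C|I|^3\big(\Lambda R^3+R/N\big),
\]
and Lemma \ref{lem:far} becomes
\begin{equation}\label{eq:rK}
|\nabla^ar_K(x)|\le C|I|^5\,\frac{\Lambda\phi+R}N\,|x-x_K|^{-2-a},\qquad K\subset I,\quad|x-x_K|\ge w/4 .
\end{equation}

We now sum these bounds in the identity
\begin{equation}\label{eq:split}
u_{I^c}=-\frac1N\sum_{j\notin I}G(\cdot,X_j)e_z+\sum_{K'\not\subset I}r_{K'} .
\end{equation}
For $K\subset I$ and $x\in B_K\cap\Omega$, Lemma \ref{lem:sums} and \eqref{eq:sizes} give
\[
|\nabla u_{I^c}(x)-\nabla u_\rho(x)|\le C\eps^{1/2}+Cn^5(\Lambda\phi+R)\eps^{-1}\le C\eps^{1/2}+(\Lambda+1)\eps .
\]
Taking the supremum and absorbing $\Lambda\eps$, we conclude that
\begin{equation}\label{eq:Lambda}
\Lambda\le C,\qquad \|\nabla u_{I^c}-\nabla u_\rho\|_{L^\infty(B_K\cap\Omega)}\le C\eps^{1/2}\quad\text{for }K\subset I .
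\end{equation}

\paragraph{The velocity of a particle:} Let $i\in I$. Since $V_i$ is the mean of $u_I+u_{I^c}$ over $B(X_i,\kappa R)$, the Sobolev inequality and \eqref{eq:uI} imply
\begin{equation}\label{eq:Vi}
|V_i-u_{I^c}(X_i)|\le C\Lambda R+CR^{-1/2}\|u_I\|\le Cn^{5/2}\eps d\le\sigma/4 .
\end{equation}
Using \eqref{eq:split} and Lemma \ref{lem:sums} with $k=1$, we obtain
\begin{equation}\label{eq:Vi2}
V_i=u_\rho(X_i)+\sum_{K\not\subset I}r_K(X_i)+O(\eta).
\end{equation}
By \eqref{eq:rK} and Lemma \ref{lem:sums}, the isolated particles contribute at most $C(\phi+R)$ to the sum. The other clusters contribute at most
\begin{equation}\label{eq:nonisol}
Cn^6\eps^{1/12}(\phi+R)=o(\phi+R),
\end{equation}
because $6/100<1/12$. As $R\le\eta$, this proves \eqref{eq:cons}.

\paragraph{Relative velocities:} Put
\[
b_K(x)=\frac{|K|}N\big(|x-x_K|^{-2}+\eps^2|x-x_K|^{-3}\big).
\]
Since $n^5(\phi+R)\le\eps^2$, estimates \eqref{eq:green} and \eqref{eq:rK} give, for $|x-x_K|\ge w/4$,
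\begin{equation}\label{eq:bK}
|u_K(x)|\le C|x-x_K|\,b_K(x),\qquad |\nabla u_K(x)|\le Cb_K(x).
\end{equation}
These bounds hold trivially outside $\Omega$.

Let $i\in I$, $j\in J$ and $K\not\subset I\cup J$. We claim that
\[
|u_K(X_i)-u_K(X_j)|\le C|X_i-X_j|\big(b_K(X_i)+b_K(X_j)\big).
\]
If $|X_i-X_j|\le\frac14|X_i-x_K|$, integrate the second bound of \eqref{eq:bK} along the segment. Otherwise both points lie within $5|X_i-X_j|$ of $x_K$, and the first bound applies. By Lemma \ref{lem:sums}, the sum of these differences over $K$ is at most $C|X_i-X_j|$.

If $I=J$, this controls $u_{I^c}(X_i)-u_{J^c}(X_j)$. If $I\ne J$, two more terms appear, and \eqref{eq:bK} gives
\[
|u_J(X_i)|+|u_I(X_j)|\le C\frac nN\Big(\frac1w+\frac{\eps^2}{w^2}\Big)\le Cn\eps^{3/2}d\le\sigma/2 .
\]
Together with \eqref{eq:Vi}, this proves \eqref{eq:lip}. \qed

\subsection{Proof of estimate \eqref{eq:cons2}}

We have to compute $r_K$ to leading order for an isolated sphere $K=\{j\}$. Let $E=Du_\rho(X_j)$, and let $W$ be the divergence-free field of $\dot H^1(\R^3)$ such that
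\[
\langle W,v\rangle=-5\int_{P_j}E:Dv\qquad\text{for all divergence-free }v\in\dot H^1(\R^3).
\]
This is Einstein's disturbance flow around a sphere in a pure strain. Its classical property is that $W=-E(x-X_j)$ in $P_j$; see \cite{E,KK}.

Let $z$ be the orthogonal projection of $W$ onto $\cH$. The space $\cH$ contains all divergence-free test fields supported in $B(X_j,w)$, and $w/R\to\infty$. After rescaling by $R$, the density of divergence-free test fields in $\dot H^1(\R^3)$ shows that
\[
\|W-z\|=o(R^{3/2}).
\]
This is uniform because $W$ is linear in the bounded matrix $E$.

Consider
\[
y=u_K-z,\qquad f=u_{K^c}-\nabla u_\rho(X_j)(x-X_j)+z-W .
\]
For $v\in\cH$ rigid on $P_j$ we have $\langle z,v\rangle=0$, hence $\langle y,v\rangle=F_K(v)$. On $P_j$,
\[
y+f=u+\big(E-\nabla u_\rho(X_j)\big)(x-X_j),
\]
which is rigid. Moreover $\|\nabla f\|_{L^2(B_K)}=o(R^{3/2})$ by \eqref{eq:Lambda} and \eqref{eq:reg}. Lemma \ref{lem:energy}, applied with $\zeta=\Pi_K(f-\bar f)$, therefore gives
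\[
\|y\|\le o(R^{3/2})+CN^{-1}R^{-1/2}.
\]

Now let $g$ and $v$ be as in the proof of Lemma \ref{lem:far}, and set $\xi=\Pi_K(v-v(X_j))$. The field $v-\xi$ equals $v(X_j)$ on $P_j$, so $\langle y,v\rangle=-\frac1Nv(X_j)\cdot e_z+\langle y,\xi\rangle$. It follows that
\[
\int r_K\cdot g=-5\int_{P_j}E:Dv+\langle y,\xi\rangle,\qquad
|\langle y,\xi\rangle|\le\Big(o(R^3)+C\frac RN\Big)\|\nabla v\|_{L^\infty(B_K)} .
\]
Recall that $|P_j|=\phi/N$ and $R=o(w)$. By duality and \eqref{eq:green}, for $|x-X_j|\ge w/2$,
\[
\Big|r_K(x)+\frac{5\phi}N\Gamma(x,X_j)Du_\rho(X_j)\Big|\le\frac{o(\phi)+CR}N\,|x-X_j|^{-2}.
\]

We insert this in \eqref{eq:Vi2}. The non-isolated particles are handled by \eqref{eq:nonisol}. By the third bound of Lemma \ref{lem:sums}, they can be added to the sum below at a cost $o(\phi)$. Thus
\[
V_i=u_\rho(X_i)-\frac{5\phi}N\sum_{j\notin I}\Gamma(X_i,X_j)Du_\rho(X_j)+O(\eta)+o(\phi).
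\]
By \eqref{eq:reg} and the last statement of Lemma \ref{lem:sums}, the second term equals $\phi\,u_\rho^1(X_i)+O(\eps^{1/2}\phi)$. This proves \eqref{eq:cons2} and completes the proof of Proposition \ref{prop:static}. \qed

\section{The mean-field limit}\label{sec:dynamic}

\subsection{Proof of Theorem \ref{thm:1}}

Write $\rho=\rho^N$. It is the push-forward of $\rho_0^N$ by the measure-preserving flow $Y$ \cite{L,M2}. Hence it is a probability density bounded by a constant independent of $t$ and $N$. Let $L$ be the constant of Proposition \ref{prop:static} associated with that bound. Define the continuous function
\[
\eta(t)=\ell+\max_i\ \operatorname*{ess\,sup}_{a\in A_i}|X_i(t)-Y(t,a)| .
\]
Coupling $X_i(t)$ with the image under $Y(t)$ of the uniform measure on $A_i$ shows that $W_\infty(\mu_N(t),\rho(t))\le\eta(t)$. Also $d\le\eta(t)$ and $\eta(0)\le2\ell$.

Let $T=c\log(1/\eps)$, with $c$ to be chosen. Let $t^*\in[0,T]$ be the largest time such that, almost everywhere on $[0,t^*]$ and for all $i,j$,
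\begin{equation}\label{eq:boot}
|\dot X_i-\dot X_j|\le L|X_i-X_j|+\sigma,\qquad |\dot X_i-u_{\rho(t)}(X_i)|\le L(\eta+\phi).
\end{equation}

\paragraph{Estimates up to $t^*$:} By the first inequality and Gronwall's lemma,
\begin{equation}\label{eq:back}
|X_i^0-X_j^0|\le e^{Lt}\big(|X_i(t)-X_j(t)|+\sigma\big),\qquad t\le t^* .
\end{equation}
Since $\p_tY=u_\rho(Y)$ and $u_\rho$ is Lipschitz, the second inequality gives $\eta(t)\le2\ell+C\int_0^t(\eta+\phi)$. Hence, for some $C_1$,
\begin{equation}\label{eq:eta}
\eta(t)\le C_1e^{C_1t}(\ell+\phi),\qquad t\le t^* .
\end{equation}
Choose $c$ so that $e^{(3L+C_1)T}\le\eps^{-1/400}$.

\paragraph{Propagation of the assumptions:} Let $t\le t^*$.

By \eqref{eq:back}, centers lying in a ball of radius $2d$ at time $t$ were initially in a ball of radius $5e^{Lt}d$. That ball is covered by $Ce^{3Lt}$ balls of radius $\ell$. By (H1), the number of such centers is at most
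\[
Ce^{3Lt}\log N\le C\eps^{-3/400}\le n .
\]

Two centers at distance less than $2w$ at time $t$ were initially at distance less than $3e^{Lt}w\le\eps^{1/8}d$. By (H2), at most $\eps^{1/4}N$ centers have such a neighbor.

Finally, $\ell+\phi\le\eps^{3/2}$ by \eqref{eq:sizes}, so \eqref{eq:eta} gives $\eta(t)\le\eps/2$.

\paragraph{Conclusion:} The three properties just obtained are stronger than (A1)--(A3), with room to spare. Therefore, for $t$ close to $t^*$, Proposition \ref{prop:static} applies to every configuration $q'$ close to $q(t)$, with density $\rho(t)$ and $\eta=\eta(t)+|q'-q(t)|$.

Inequalities \eqref{eq:lip}--\eqref{eq:cons2} are convex in the velocities and continuous in the positions. By the definition \eqref{eq:incl} of a motion, they hold with $\dot X_i$ in place of $V_i$ for almost every such $t$. Thus \eqref{eq:boot} holds beyond $t^*$ unless $t^*=T$. Hence $t^*=T$, and \eqref{eq:eta} is the desired estimate. \qed

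\begin{remark}
Assumption (H2) was only used in \eqref{eq:nonisol}. Without it, \eqref{eq:rK} bounds the sum in \eqref{eq:Vi2} by $Cn^5(\phi+R)\le C(\phi^{59/60}+d)$. So Theorem \ref{thm:1} holds under (H1) alone, with $\phi^{59/60}$ in place of $\phi$.
\end{remark}

\subsection{Proof of Theorem \ref{thm:2}}

By a weak solution we mean a pair $\rho\in L^\infty(\R_+;L^1\cap L^\infty)$, $u^\phi\in L^\infty(\R_+;\cH)$ that solves the equations in the sense of distributions. By the DiPerna--Lions theory \cite{DL}, $\rho(t)$ is the push-forward of $\rho_0^N$ by the measure-preserving Lagrangian flow $Y$ of $u^\phi$. In particular it obeys the same bound as before.

Define $\mathcal T v\in\cH$ by $\langle\mathcal Tv,\varphi\rangle=-5\int\rho\,Dv:D\varphi$ for $\varphi\in\cH$. Equation \eqref{eq:einstein} reads $u^\phi=u_\rho+\phi\,\mathcal Tu^\phi$, and $u_\rho^1=\mathcal Tu_\rho$. The $L^4$ estimate for the Stokes problem states that a force $\div F$ produces a velocity whose gradient is bounded in $L^4$ by $C\|F\|_{L^4}$ \cite[Chapter IV]{G}. Hence $\mathcal T$ is bounded on $\{v\in\cH:\nabla v\in L^4\}$, a space which embeds into bounded continuous fields. A Neumann series gives
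\begin{equation}\label{eq:neumann}
\|u^\phi-u_\rho-\phi\,u_\rho^1\|_{L^\infty}\le C\phi^2 .
\end{equation}

In particular $\p_tY=u_\rho(Y)+O(\phi)$. The proof of Theorem \ref{thm:1} thus applies to this pair $(\rho,Y)$, and shows that \eqref{eq:cons2} holds along the motion on $[0,T]$. Subtracting \eqref{eq:neumann} and using \eqref{eq:reg}, we find for almost every $a\in A_i$
\[
|\dot X_i-\p_tY(t,a)|\le C\eta+C\phi\,\eta^{1/2}+o(\phi)\le C\eta+o(\phi),
\]
since $\eta\le\eps$. Gronwall's lemma yields $\eta(t)\le Ce^{Ct}(\ell+o(\phi))$. \qed

\subsection{Proof of Theorem \ref{thm:3}}

Here constants may depend on $\rho_0$. Given all other centers, the region forbidden to $X_1^0$ has volume at most $8\phi+CR$. Its conditional density is therefore at most $\theta\rho_0$, with $\theta=1+O(\phi+R)$. By successive conditioning, the joint density of any $k$ centers is at most $\theta^k\rho_0^{\otimes k}$.

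\paragraph{The initial configuration:} Choose at most $CN$ balls of radius $2\ell$ such that every ball of radius $\ell$ meeting the support of $\rho_0$ lies in one of them. A given one contains at least $k=\lceil M\log N\rceil$ centers with probability at most
\[
\binom Nk(C\ell^3)^k\le(Ce/M)^k\le N^{-2},
\]
if $M$ is large. So (H1) fails with probability $O(1/N)$.

A given center has a neighbor within distance $\eps^{1/8}d$ with probability at most $C\eps^{3/8}$. By Markov's inequality, (H2) fails with probability $O(\eps^{1/8})$.

The joint density of two centers has mass $1$ and is at most $\theta^2\rho_0\otimes\rho_0$, so it converges to $\rho_0\otimes\rho_0$ in $L^1$. Computing second moments, $\int\varphi\ud\mu_N(0)\to\int\varphi\rho_0$ in probability for every continuous $\varphi$. The supports are bounded and $W_\infty(\mu_N(0),\rho_0^N)\le\ell$. Hence $W_1(\rho_0^N,\rho_0)\to0$ in probability.

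\paragraph{Stability of the limit system:} We use the argument of \cite{M2}. Let $Y^N$ and $Y$ be the flows of $\rho^N$ and $\rho$. Let $\pi$ be an optimal coupling of their data, and put
\[
\mathcal D(t)=\int|Y^N(t,a)-Y(t,b)|\ud\pi(a,b).
\]
From \eqref{eq:green},
\[
|G(x,y)-G(x,y')|\le C|y-y'|\big(|x-y|^{-2}+|x-y'|^{-2}\big).
\]
Integrating against $\rho(t,x)\ud x$ gives $\int|u_{\rho^N}-u_\rho|\,\rho\le C\mathcal D$. On the event (H1), the field $u_{\rho^N}$ is uniformly Lipschitz, so $\mathcal D'\le C\mathcal D$. Thus
\[
W_1\big(\rho^N(t),\rho(t)\big)\le e^{Ct}W_1(\rho_0^N,\rho_0).
\]
Since $c\log(1/\eps)\to\infty$, Theorem \ref{thm:1} concludes the proof. \qed

\appendix
\section{Appendix}

\subsection{Existence of motions}\label{ap:motion}

Let $\mathcal V(q)=(V_i,\omega_i)_i$ be the velocities defined by \eqref{eq:weak}. For fixed $N$ and $R$ they are bounded uniformly in $q$, because $\|u\|\le CR^{-1/2}$. A \emph{motion} is a Lipschitz curve $q(t)$ such that, for almost every $t$, $\dot Q_i=\omega_i\times Q_i$ and
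\begin{equation}\label{eq:incl}
(\dot X_i,\omega_i)_i\in\bigcap_{\delta>0}\overline{\operatorname{conv}}\,\{\mathcal V(q'):|q'-q(t)|<\delta\}.
\end{equation}
Every classical solution of \eqref{eq:micro} is a motion, and \eqref{eq:incl} reduces to \eqref{eq:micro} wherever $\mathcal V$ is continuous.

The right-hand side of \eqref{eq:incl} is bounded, has non-empty compact convex values, and has a closed graph. These are the hypotheses of the existence theorem for upper semicontinuous differential inclusions \cite[Chapter 2]{AC}. To apply it, extend the inclusion near $SO(3)^N$ by projection, and note that the equation for $Q_i$ preserves orthogonality. Hence a global motion starts from every configuration.

Motions do not create overlaps. If $P_i\cap P_j\ne\emptyset$ at $q(t)$, the same holds at nearby configurations, where the two particles therefore have the same rigid velocity. This relation passes to \eqref{eq:incl}. So $|P_i\cap P_j|$ is locally constant whenever it is positive, and by continuity it remains zero. Likewise, a particle meeting $\R^3\setminus\overline\Omega$ is at rest, so no particle crosses the wall. In particular, the centers stay at distance at least $\kappa R$ from $\p\Omega$.

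\subsection{Proof of Lemma \ref{lem:sums}}\label{ap:sums}

By (A1), a ball of radius $r\ge d$ contains at most $CnNr^3$ centers. Also $|x-X_j|\ge w/2$ for $j\notin I$. A dyadic decomposition gives, for $r\ge d$ and $k=1,2,3$,
\begin{equation}\label{eq:dyadic}
\frac1N\sum_{j\notin I,\ |x-X_j|\le r}|x-X_j|^{-k}\le Cn\Big(\frac{d^3}{w^k}+\int_d^{2r}s^{2-k}\ud s\Big).
\end{equation}
By \eqref{eq:sizes}, we have $d^3/w\le\eps d$, $d^3/w^2\le\eps$ and $d^3/w^3=\eps^{-3/4}$.

We begin with the second part. Take a coupling that moves mass by at most $\eta$, and split it according to whether $|x-X_j|\le4\eta$. The centers of $I$ are within $nw+w/4\le\eta$ of $x$, so they belong to the near part.

In the near part, \eqref{eq:dyadic} bounds the sum by $Cn(\eps d+\eta^2)\le C\eta$ if $k=1$, and by $Cn\eps$ if $k=2$. The corresponding integral is at most $C\eta^{3-k}$.

In the far part, a point $y$ coupled with $X_j$ is joined to it by a path in $\Omega$ of length at most $2\eta$. Hence $|f(X_j)-f(y)|\le C\eta|x-y|^{-k-1}$, with $|x-y|\ge3\eta$. Integration against $\rho$ gives $C\eta$ if $k=1$, and $C\eta\log N$ if $k=2$. A factor in $C^{1/2}$ adds at most $C\eta^{1/2}\int|x-y|^{-2}\rho(y)\ud y\le C\eps^{1/2}$. This proves the second part.

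The first bound of the first part follows by taking $f(y)=\frac12|x-y|^{-2}$. For the second bound, \eqref{eq:dyadic} with $r=1$ gives
\[
\frac1N\sum_{j\notin I}|x-X_j|^{-3}\le1+Cn(\eps^{-3/4}+\log N)\le\eps^{-1}.
\]
For the third bound, (A1) shows that at most $Cnd^{-2}\le\eps N$ centers are within distance $w$ of $\p\Omega$. By (A2), at most $2\eps^{1/4}N$ particles are not isolated. Splitting the sum at $r=\eps^{1/12}$, we bound it by $Cn(\eps+r)+2\eps^{1/4}r^{-2}\le Cn\eps^{1/12}$. \qed

\subsection{Proof of Lemma \ref{lem:cut}}\label{ap:cut}

The diameter of $U_K$ is at most $s=4|K|R$. If $U_K\subset\Omega$, let $x_K$ be any center of $K$. Otherwise the connected set $U_K$ contains a point $x_0\in\p\Omega$, and we set $x_K=x_0+s\nu_0$, where $\nu_0$ is the outer normal at $x_0$. In both cases $U_K\subset B_K=B(x_K,2s)$.

In the second case, the segment from $x_K$ to any $x\in U_K\setminus\Omega$ avoids $\Omega$. To see this, take coordinates centered at $x_0$ with $\nu_0=e_3$. Since $s=o(1)$, we have $\Omega=\{y_3<h(y')\}$ in $B(0,4s)$, with $h(0)=0$ and $|\nabla h|\le1/4$. The point $y=(1-t)x_K+tx$ then satisfies
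\[
y_3-h(y')\ge(1-t)s+t\,h(x')-h(tx')\ge(1-t)s/2\ge0 .
\]

Let $\chi\in C_c^\infty(U_K)$ equal $1$ on $\bigcup_{i\in K}B(X_i,R)$, with $|\nabla^a\chi|\le CR^{-a}$ for $a\le2$. It is obtained by mollifying the indicator function of $\bigcup_{i\in K}B(X_i,3R/2)$ at scale $R/4$. For a divergence-free $v\in H^1(B_K)$, Poincaré's formula
\[
\Psi(x)=\int_0^1t\,v\big(x_K+t(x-x_K)\big)\times(x-x_K)\ud t
\]
defines a field with $\operatorname{curl}\Psi=v$. By Minkowski's inequality and the integrability of $t^{-1/2}$,
\[
\|\Psi\|_{L^2(B_K)}\le Cs\|v\|_{L^2(B_K)},\qquad
\|\nabla\Psi\|_{L^2(B_K)}\le C\big(\|v\|_{L^2(B_K)}+s\|\nabla v\|_{L^2(B_K)}\big).
\]
We define
\[
\Pi_Kv=\operatorname{curl}(\chi\Psi)=\chi v+\nabla\chi\times\Psi .
\]
This field is divergence-free, belongs to $H^1(\R^3)$, is supported in $U_K$, and equals $v$ on the particles of $K$. If $v\in\cH$, then $\Psi=0$ on $U_K\setminus\Omega$ by the property of segments, so $\Pi_Kv\in\cH$. This proves points 1 and 2, and the first claim of point 3.

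If $v$ is $\lambda$-Lipschitz on $B_K$ and $v(x_K)=0$, then $|v|+|\nabla\Psi|\le Cs\lambda$ and $|\Psi|\le Cs^2\lambda$. Hence
\[
|\nabla\Pi_Kv|\le C\big(1+s/R+s^2/R^2\big)\lambda\le C|K|^2\lambda,
\]
which completes point 3. For an isolated particle, $s=4R$, and point 4 follows from the $L^2$ bounds above and Poincaré's inequality on $B_K$. \qed

\end{document}
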